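\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Acal}{\mathcal A}
\newcommand{\Bcal}{\mathcal B}
\newcommand{\Ccal}{\mathcal C}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Fcal}{\mathcal F}
\newcommand{\Gcal}{\mathcal G}
\newcommand{\Mcal}{\mathcal M}
\newcommand{\Ncal}{\mathcal N}
\newcommand{\Rcal}{\mathcal R}
\newcommand{\Xcal}{\mathcal X}
\newcommand{\err}{\mathrm{err}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\conv}{\mathrm{conv}}
\def\hat{\widehat}
\def\epsilon{\varepsilon}

\begin{document}

\title{Minimax Optimal Rates of Learning Monotone and Low Influence Functions in High Dimensions}
\author{Claude}
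\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to the constant in the exponent, the cost of learning a Boolean function of $d$ variables whose total influence is at most $R$. Under the uniform distribution, $2^{\Theta(R/\epsilon)}\log d$ observations are necessary and sufficient for error $\epsilon$. With membership queries, error $\epsilon$ is attained in time $d^{O(1)}2^{O(R/\epsilon)}$. The best previous bounds had $R\log R$ in the exponent. In particular, the sample complexity of learning monotone functions, and their time complexity with queries, are both $2^{\Theta(\min\{\sqrt d/\epsilon,\,d\})}$. This removes the logarithmic factor from the exponent in the 1996 bound of Bshouty and Tamon.
\end{abstract}

\section{Introduction}

A function of many variables can be learned only if it has some structure. Additivity and sparsity are the best understood forms of structure, and their minimax theory is well developed; see, e.g., Raskutti, Wainwright and Yu (2012) and Yuan and Zhou (2015). Both restrict the way in which variables may interact. Monotonicity, and more generally a bound on the total influence of the variables, allows interactions of every order. These two conditions are central in computational learning theory, and the cost of learning under them has been known only up to a logarithmic factor in the exponent.

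Let $\Xcal=\{-1,1\}$, let $\Pi$ be the uniform distribution on $\Xcal^d$, and let $x^{\oplus j}$ be $x$ with its $j$th coordinate flipped. For $f:\Xcal^d\to\mathbb R$, write
$$
D_jf(x)=\frac{f(x)-f(x^{\oplus j})}2,\qquad I_j(f)=\|D_jf\|_{L_1(\Pi)},\qquad I(f)=\sum_{j=1}^dI_j(f).
$$
The quantity $I(f)$ is the total influence of $f$. For an additive function $\sum_j\theta_jx_j$ it equals $\|\theta\|_{\ell_1}$, so the set
$$
\Bcal_R^d=\left\{f:\Xcal^d\to[-1,1]:\ I(f)\le R\right\}
$$
is an $\ell_1$ ball with no additivity constraint. Denote by $\Fcal_R^d$ the set of its $\{-1,1\}$-valued members. Every monotone Boolean function belongs to $\Fcal^d_{\sqrt d}$; see, e.g., O'Donnell (2014). We consider two ways of collecting data. In the first, we observe $n$ independent copies of $(X,Y)$, where $X\sim\Pi$ and $Y\in\{-1,1\}$. In the second, we may query an unknown function $g:\Xcal^d\to\{-1,1\}$ at points of our choice. Write $\err(h,g)=\Pi\{h\ne g\}$.

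Bshouty and Tamon (1996) learn monotone functions to error $\epsilon$ with
$$
2^{O(\sqrt d\,\log d/\epsilon)}
$$
samples and time. Blais et al.\ (2015) showed that $2^{\Omega(\min\{\sqrt d/\epsilon,d\})}$ queries are needed. The factor $\log d$ between the exponents has remained; see Black (2024). For the class $\Fcal_R^d$ and fixed $\epsilon$, Kelman et al.\ (2020) gave a query algorithm with running time $d^{O(1)}2^{O(R\log R)}$. The known route to removing either logarithm is the Fourier entropy-influence conjecture of Friedgut and Kalai (1996), which is open; see Paraashar and Saurabh (2026) for a recent account.

We remove both logarithms without this conjecture. Our results imply that the minimax excess risk over $\Fcal_R^d$ from $n$ observations is
\begin{equation}\label{eq:rate}
\Rcal(n,d)\asymp\frac{R}{\log(n/\log d)},\qquad 2^{CR}\log d\le n\le2^{cd},
\end{equation}
for $R\ge1$ and absolute constants $c,C>0$. With queries, the optimal exponent is also attained in running time. For fixed accuracy, the class that can be learned in polynomial time thereby grows from $R=O(\log d/\log\log d)$ to $R=O(\log d)$. By (\ref{eq:rate}), no larger order is possible.

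One step of our argument has a parallel in Yuan and Zhou (2015). For additive models over an $\ell_q$ ball, they split the components at a threshold. Summability limits both the number of large components and the total contribution of the small ones. As a result, the cost of \emph{locating} the relevant variables and the cost of \emph{estimating} functions of them enter the optimal rate as two separate summands. We use a similar separation at every scale of a recursive bisection of the variables. It ensures that location, although repeated at each scale, is absorbed by a cost that has to be paid anyway. To pass from one scale to the next we need a substitute for additivity, and this is our main new tool. We show that approximation errors, once summed over all resolutions, are subadditive across blocks of variables for arbitrary nonlinear classes.

Several ideas are borrowed. Combining a threshold with hypercontractivity goes back to Friedgut (1998). Random partitions were used for functions of small influence by Bourgain and Kalai (1997) and Kelman et al.\ (2020), who bound the number of significant Fourier coefficients. We bound the length of a nonlinear description instead. Our subadditivity lemma and our algorithm can be viewed as nonlinear versions of the sparse grids of Smolyak (1963). Metric entropy on the cube has been studied for low degree polynomials by Eskenazis, Ivanisvili and Streck (2023), and regression under an influence constraint by Biau (2026).

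Section \ref{sec:prep} collects the tools that we need. The main results are stated in Section \ref{sec:main} and proved in Section \ref{sec:proof}.

\section{Functions of Bounded Influence}\label{sec:prep}

Throughout, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L_2$ of the uniform measure, and $\|\cdot\|_p$ to $L_p$. Constants denoted by $c$ or $C$, and those in $O(\cdot)$, are absolute. We refer to O'Donnell (2014) for the standard facts below.

\subsection{Influence and screening}

Expand $f=\sum_S\hat f(S)\chi_S$, where $\chi_S(x)=\prod_{j\in S}x_j$. Let $Q_k^U$ be the projection onto the characters with $|S\cap U|\le k$. We write $Q_k$ when $U$ contains all coordinates. Let $\EE_Jf$ be the conditional expectation of $f$ given $x_J$. This operation increases neither $\|f\|_\infty$ nor any $I_j(f)$. A \emph{fiber of $f$ over $U$} is a function of $x_U$ obtained by fixing the other coordinates. The \emph{noise operator} with parameter $\rho\in[0,1]$ multiplies $\hat f(S)$ by $\rho^{|S|}$. It is convolution with a probability measure.

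Since $D_jf=\sum_{S\ni j}\hat f(S)\chi_S$, we have
\begin{equation}\label{eq:tail}
\sum_S|S|\hat f(S)^2\le I(f)\qquad\text{whenever }\|f\|_\infty\le1.
\end{equation}
The Bonami--Beckner inequality gives, for every $f$,
\begin{equation}\label{eq:hyper}
\|Q_kf\|\le2^{k/2}\|f\|_{3/2}.
\end{equation}
The thresholding step takes the following form.

\begin{lemma}\label{le:screen}
Let $\|f\|_\infty\le1$, and let $J$ consist of $m$ coordinates with the largest $I_j(f)$. Then
$\|Q_k(f-\EE_Jf)\|^2\le2^km^{-1/4}I(f)$.
\end{lemma}

\begin{proof}
For $j\notin J$ we have $I_j(f)\le I(f)/m$. By (\ref{eq:hyper}) and $|D_jf|\le1$,
$$
\|Q_k(f-\EE_Jf)\|^2\le\sum_{j\notin J}\|Q_kD_jf\|^2\le2^k\sum_{j\notin J}I_j(f)^{4/3}\le2^km^{-1/3}I(f)^{4/3}.
$$
The left side is at most one, so it is also bounded by the right side to the power $3/4$.
\end{proof}

The projection $Q_k$ does not respect the $L_1$ and $L_\infty$ norms. A smooth truncation comes close enough for our purposes.

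\begin{lemma}\label{le:trunc}
There is an integer $C_0$ such that the following holds with $\Lambda_u=2^{C_0u^2}$. Let $k\ge1$ and $\|f\|_\infty\le1$. Then there is $\tilde f$ of degree at most $k$ with $\|\tilde f\|\le1$ and $\|f-\tilde f\|^2\le10I(f)/k$. Moreover, there are $f^{(1)},f^{(2)},\dots$ such that, for all $u$ and $j$,
$$
\|f^{(u)}-\tilde f\|\le2^{-u},\qquad\|f^{(u)}\|_\infty\le\Lambda_u,\qquad I_j(f^{(u)})\le\Lambda_uI_j(f).
$$
\end{lemma}

\subsection{Complexity on product spaces}

View a function of two arguments $(y,z)$, each uniform on a finite set, as a matrix. Suppose that its columns and its rows have short descriptions at each resolution. The next lemma combines them into a description of the whole matrix. The coefficient one in front of the two sums on the right of (\ref{eq:tensor}) is what allows us to iterate.

\begin{lemma}\label{le:tensor}
Let $\mathsf U$ and $\mathsf V$ be positive semi-definite operators acting on $y$ and on $z$ respectively, with $L_\infty$ operator norms at most $\Lambda$, where $\Lambda\ge1$. Write $\|g\|_*^2=\langle\mathsf Ug,\mathsf Vg\rangle$. Let $F$ be a random function with finitely many possible values. For $0\le s<T$, let $A_s$ and $B_s$ be determined by $F$. Assume that every column $A_s(\cdot,z)$ lies in a fixed set $\Ccal_s$ and every row $B_s(y,\cdot)$ lies in a fixed set $\Rcal_s$. Assume that these sets consist of functions bounded by one and have at most $\exp(2^sH)$ elements, where $H\ge1$.

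Then for every $\eta\in(0,1]$ there are conditional expectations $G_0,\dots,G_{T-1}$ of $F$ such that $G_t$ has at most $\exp(2^{t+9}T^5\Lambda^4\eta^{-2}H^2)$ possible values and
\begin{equation}\label{eq:tensor}
\sum_{t<T}\EE\|F-G_t\|_*^2\le\sum_{s<T}\EE\|F-A_s\|_*^2+\sum_{s<T}\EE\|F-B_s\|_*^2+\eta.
\end{equation}
\end{lemma}

For the algorithm we use an online learner instead. It is an instance of following the regularized leader with delayed feedback; see, e.g., Cesa-Bianchi and Lugosi (2006) and Joulani, Gy\"orgy and Szepesv\'ari (2013).

Let $\Ccal$ be a finite set of functions on $\Xcal^M$ with $\log(2|\Ccal|)\le H$ and $\max_{c\in\Ccal}\|c\|_\infty\le H$, where $H\ge1$. For a probability vector $p$ on $\Ccal$, write $c_p=\sum_cp(c)c$. Let $P_1,\dots,P_T$ be fixed linear maps from functions on $\Xcal^M$ to functions on a cube $\Xcal^U$, which are contractions in $L_2$ and in $L_\infty$. In round $t$, a function $r_t$ on $\Xcal^U$ is chosen, possibly depending on earlier rounds. Then $N$ fresh uniform points $y_{t1},\dots,y_{tN}\in\Xcal^U$ are drawn. Given integers $u,\tau\ge1$, let $p_t$ maximize
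\begin{equation}\label{eq:ftrl}
\sum_{s=1}^t\frac1N\sum_{i=1}^Nr_s(y_{si})\,(P_sc_p)(y_{si})-4u^2\tau^2\|c_p\|^2-\frac1{u^2H}\sum_cp(c)\log\bigl(|\Ccal|p(c)\bigr).
\end{equation}
For $t\le0$ the first sum is empty.

\begin{lemma}\label{le:online}
There is a constant $C_1$ such that, if $N\ge C_1u^4H^4$, then every fixed $c\in\conv(\Ccal)$ satisfies
$$
\EE\sum_{t=1}^T\langle r_t,P_t(c-c_{p_{t-\tau}})\rangle\le4u^2\tau^2\|c\|^2+\frac1{u^2}+\frac1{8u^2}\,\EE\sum_{t=1}^T\|r_t\|^2.
$$
\end{lemma}

Lemmas \ref{le:trunc}--\ref{le:online} are proved in the Appendix.

\section{Main Results}\label{sec:main}

In what follows $R\ge1$ and $0<\epsilon\le1$. We begin with a lower bound. It holds for adaptive queries, and therefore also for noiseless random observations.

\begin{theorem}\label{th:lower}
Let $\epsilon\le2^{-8}$ and $R/\epsilon\le d$. Suppose that for every $f\in\Fcal_R^d$ a randomized procedure makes at most $n$ queries to $f$ and, with probability at least $1/2$, returns $h$ with $\err(h,f)\le\epsilon$. Then
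$$
n\ge2^{R/(256\epsilon)}\log d.
$$
\end{theorem}

The construction adapts the decision tree packing of Eskenazis, Ivanisvili and Streck (2023). The substance of the paper lies in the matching upper bounds. Let $\Fcal$ be any nonempty subset of $\Fcal_R^d$. Let $\Gcal$ be a maximal subset of $\Fcal$ whose distinct members satisfy $\err(f,f')>\epsilon/2$. Consider the least squares estimator
$$
\hat f=\mathop{\rm argmin}_{f\in\Gcal}\frac1n\sum_{i=1}^n[Y_i-f(X_i)]^2.
$$

\begin{theorem}\label{th:upper}
There is an absolute constant $C$ such that
\begin{equation}\label{eq:entropy}
\log|\Gcal|\le2^{CR/\epsilon}\log(ed).
\end{equation}
If $n\ge2^{CR/\epsilon}\log(ed/\delta)$, then for any conditional law of $Y$ given $X$, with probability at least $1-\delta$,
$$
\PP\{\hat f(X)\ne Y\}\le\min_{f\in\Fcal}\PP\{f(X)\ne Y\}+\epsilon.
$$
\end{theorem}

Theorems \ref{th:lower} and \ref{th:upper} give (\ref{eq:rate}), where $\Rcal(n,d)$ is the least excess risk that can be guaranteed with probability $2/3$. The estimator $\hat f$ is not computationally efficient. When queries are allowed, the running time can match the lower bound as well. For an arbitrary $g:\Xcal^d\to\{-1,1\}$, write $\opt=\min\{\err(f,g):f\in\Fcal_R^d\}$.

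\begin{theorem}\label{th:time}
There are randomized algorithms that, given $R$, $\epsilon$ and query access to $g$, return a function $h:\Xcal^d\to\{-1,1\}$ with the following guarantees. In each case the time bound also covers the evaluation of $h$ at any point, without further queries.
\begin{enumerate}
\item[(a)] In time $d^{O(1)}2^{O(R/\epsilon^4)}$, we have $\err(h,g)\le\opt+\epsilon$ with probability at least $9/10$.
\item[(b)] If $\opt\le2^{-13}\epsilon$, and in particular if $g\in\Fcal_R^d$, then in time $d^{O(1)}2^{O(R/\epsilon)}$ we have $\err(h,g)\le\epsilon$ with probability at least $4/5$.
\end{enumerate}
\end{theorem}

Now take $R=\sqrt d$. For $\epsilon$ below an absolute constant, the lower bound $2^{\Omega(\min\{\sqrt d/\epsilon,d\})}$ is known for learning monotone functions with queries (Blais et al., 2015), and for testing monotonicity from random examples with two-sided error (Black, 2024, Theorem 1.1). An upper bound of $2^{O(d)}$ is trivial. The proof of Theorem \ref{th:upper} also shows that the minimal empirical error over $\Gcal$ estimates the distance to $\Fcal$ within $\epsilon$, which gives a tester. We therefore obtain the following.

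\begin{corollary}
For $\epsilon$ below an absolute constant, each of the following is $2^{\Theta(\min\{\sqrt d/\epsilon,\,d\})}$ under the uniform distribution: the number of random examples needed to learn a monotone function to error $\epsilon$; the time needed to learn it with membership queries; and the number of random examples needed to test monotonicity at distance $\epsilon$.
\end{corollary}

It may help to explain informally where the logarithm is saved. Split the variables into about $R$ random blocks, so that a typical fiber over one block has constant influence. If we approximate one block at a time, the errors add up. Each block then needs accuracy $1/R$, at a cost polynomial in $R$, and the product of these costs is $2^{O(R\log R)}$. We keep instead a whole sequence of approximations, of geometrically increasing cost, and control the sum of their errors. Each block adds only a constant to this sum. A sequence of length $O(R)$ therefore contains an accurate member.

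We do not prove the entropy-influence conjecture, since our approximations are not sparse polynomials. Nor do we improve the running time of Bshouty and Tamon (1996) when only random examples are available.

\section{Proofs}\label{sec:proof}

\subsection{Lower bounds}

Choose an integer $a$ with $16\epsilon\le2^{-a}<32\epsilon$, and put $b=\lfloor R/(64\epsilon)\rfloor$. Then $a,b\ge4$ and $a+b\le d/2$. Divide the coordinates into $a$ gate bits, $b$ address bits and $d'\ge d/2$ data bits. For a map $\pi$ from the $2^b$ addresses to the data bits, let $f_\pi(x)=x_{\pi(\text{address})}$ if all gate bits equal one, and $f_\pi(x)=1$ otherwise. Each gate or address bit has influence at most $2^{-a}$, and the data bits have total influence $2^{-a}$. Hence
$$
I(f_\pi)\le2^{-a}(a+b+1)\le5/16+R/2\le R.
$$

If $\pi$ and $\pi'$ differ on a fraction $\theta$ of the addresses, then $\err(f_\pi,f_{\pi'})\ge8\epsilon\theta$. So two functions within $\epsilon$ of the same $h$ have $\theta\le1/4$, and at most $(2d'^{1/4})^{2^b}$ of the $f_\pi$ are within $\epsilon$ of any given $h$. For a fixed random seed the procedure has at most $2^n$ outputs. For uniformly random $\pi$ it therefore succeeds with probability at most
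$$
2^n(2d'^{-3/4})^{2^b}\le2^nd'^{-2^{b-1}}.
$$
Thus $n\ge2^{b-1}\log_2d'-1\ge2^{b/2}\log d$, which proves Theorem \ref{th:lower}.

\subsection{Upper bounds}

Both remaining theorems rest on the following packing bound.

\begin{proposition}\label{pr:pack}
Let $k\ge1$ be an integer and $0<\delta\le1$. If $f_1,\dots,f_N\in\Bcal_k^d$ satisfy $\|Q_k(f_i-f_j)\|>\delta$ for all $i\ne j$, then
$$
\log N\le2^{Ck\log^4(e/\delta)}\log(ed).
$$
\end{proposition}

In Steps 1--3, $F$ is a random function from a cube to $[-1,1]$ with finitely many possible values. Define
$$
e_k(F,H)=\min_{\Ccal:\,\log|\Ccal|\le H}\ \EE\min_{c\in\Ccal}\|Q_k(F-c)\|^2.
$$
This is at most one and is non-increasing in $H$. The members of an optimal $\Ccal$ can be taken to be conditional means of $F$. They are then bounded by one and depend only on variables on which $F$ depends. Call a pair $(\psi,\phi)$ \emph{valid for $k$} if $\psi\ge12k$ and
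$$
\sum_{t\ge0}e_k\bigl(F,2^{\psi+t}\log(ed)\bigr)\le\phi
$$
for every $d$ and every $F$ on $\Xcal^d$ with $\EE I(F)\le k$.

\paragraph{Step 1. Separating location from estimation.}
Let $\EE I(F)\le k$ and $m\ge1$. Let $J=J(F)$ be as in Lemma \ref{le:screen}, and let $\bar F$ be $\EE_JF$ with its variables renumbered $1,\dots,m$. If $d<m$, we add dummy variables instead. Then $\EE I(\bar F)\le k$. There are at most $d^m$ choices of $J$, so orthogonality and Lemma \ref{le:screen} give
\begin{equation}\label{eq:sep}
e_k(F,H+m\log d)\le e_k(\bar F,H)+k2^km^{-1/4}.
\end{equation}

The function $Q_k\bar F$ lies in the unit ball of a space of dimension at most $(2m)^k$. This ball has a $1/m$-net of log-cardinality at most $(2m)^k\log(3m)$. Taking $m=2^i$ in (\ref{eq:sep}) yields
$$
e_k\bigl(F,2^{(k+1)(i+1)}\log(ed)\bigr)\le4^k2^{-i/4}.
$$
Summing a geometric series, we get for every integer $i\ge0$
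\begin{equation}\label{eq:crude}
\sum_{t\ge(k+1)(i+1)}e_k\bigl(F,2^t\log(ed)\bigr)\le7(k+1)4^k2^{-i/4}.
\end{equation}

Now fix $m=2^{12k}$ and $T=(k+1)(12k+1)$. If $\psi\ge12k$, then $2^{\psi+t}\log(ed)\ge2^{\psi+t}+m\log d$. Use (\ref{eq:sep}) for $t<T$, and (\ref{eq:crude}) with $i=12k$ for $t\ge T$. This gives
\begin{equation}\label{eq:reduce}
\sum_{t\ge0}e_k\bigl(F,2^{\psi+t}\log(ed)\bigr)\le\sum_{t<T}e_k(\bar F,2^{\psi+t})+Tk4^{-k}+7(k+1)2^{-k}.
\end{equation}
Thus locating the variables has not increased the offset $\psi$.

\paragraph{Step 2. Bisection.}
Put $\theta=k^{3/4}$ and $k'=\lceil k/2+3\theta\rceil$, and let $k$ be so large that $k'\le2k/3$. We claim that if $(\psi',\phi')$ is valid for $k'$, then
\begin{equation}\label{eq:rec}
\psi=2\psi'+C\theta,\qquad\phi=2\phi'+Ce^{-k^{1/4}/16}
\end{equation}
is valid for $k$. Note that $\psi\ge24k'\ge12k$.

Assign each of the $m$ variables of $\bar F$ independently and uniformly to one of two sets $U,V$. Call $S$ \emph{balanced} if $|S|\le k$ and both $|S\cap U|$ and $|S\cap V|$ are at most $k/2+\theta$. Let $Q$ be the projection onto the balanced characters.

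The numbers $\EE I_j(\bar F)$ lie in $[0,1]$ and sum to at most $k$. By Chebyshev's inequality, with probability at least $3/4$ their sums over $U$ and over $V$ are both at most $k'$. By Hoeffding's inequality, a given $S$ with $|S|\le k$ is unbalanced with probability at most $2e^{-2\sqrt k}$. By Markov's inequality we can therefore fix a partition for which both sums are at most $k'$ and
\begin{equation}\label{eq:unbal}
\EE\|(Q_k-Q)\bar F\|^2\le4e^{-2\sqrt k}.
\end{equation}

Let $r=\lceil\theta\rceil$, $\rho=2^{-1/(k/2+2\theta)}$, $\eta=e^{-k^{1/4}/8}$ and
$$
W(a)=\PP\{\mathrm{Binomial}(r,\rho^a)\ge r/2\}.
$$
For $a\le k/2+\theta$ we have $\rho^a\ge\frac12+\frac\theta{4k}$. For $a\ge k'$ we have $\rho^a\le\frac12-\frac\theta{4k}$. By Hoeffding's inequality, $W(a)\ge1-\eta$ in the first case and $W(a)\le\eta$ in the second.

Let $\mathsf U$ and $\mathsf V$ multiply $\chi_S$ by $W(|S\cap U|)$ and $W(|S\cap V|)$ respectively. If $\mathsf T$ is the noise operator with parameter $\rho$ acting on $x_U$, then $\mathsf U=\sum_{i\ge r/2}\binom ri\mathsf T^i(1-\mathsf T)^{r-i}$. Hence $\mathsf U$, and likewise $\mathsf V$, has $L_\infty$ operator norm at most $\Lambda=3^r$. In the notation of Lemma \ref{le:tensor}, every $g$ with $\|g\|\le2$ satisfies
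\begin{equation}\label{eq:norms}
\|Qg\|^2-8\eta\le\|g\|_*^2\le\min\left\{\|Q_{k'}^Ug\|^2,\|Q_{k'}^Vg\|^2\right\}+4\eta.
\end{equation}

A uniformly random fiber of $\bar F$ over $U$ has expected total influence at most $k'$. Regard it as a function on $\Xcal^m$ and apply the validity of $(\psi',\phi')$. With $H=2^{\psi'}\log(em)$, we obtain sets $\Ccal_s$ of functions of $x_U$ bounded by one, with $\log|\Ccal_s|\le2^sH$. Replacing each fiber by its best approximation in $\Ccal_s$ defines functions $A_s$ with
$$
\sum_s\EE\|Q_{k'}^U(\bar F-A_s)\|^2\le\phi'.
$$
The fibers over $V$ give functions $B_s$ in the same way.

Apply Lemma \ref{le:tensor}, and approximate $\bar F$ by $QG_t$. This function has at most $\exp(2^{\psi+t})$ possible values, because
$$
2^9T^5\Lambda^4\eta^{-2}\log^2(em)\le2^{C\theta}.
$$
Also $\|Q_k(\bar F-QG_t)\|^2=\|(Q_k-Q)\bar F\|^2+\|Q(\bar F-G_t)\|^2$. By (\ref{eq:tensor}), (\ref{eq:unbal}) and (\ref{eq:norms}),
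$$
\sum_{t<T}e_k(\bar F,2^{\psi+t})\le2\phi'+\eta+16T\eta+4Te^{-2\sqrt k}.
$$
Together with (\ref{eq:reduce}) and $T=O(k^2)$, this proves the claim.

\paragraph{Step 3. Solving the recursion.}
Fix an integer $\ell\ge1$ and let $K=C\ell^4$, where $C$ is a large integer. Then Step 2 applies to every $k>K$, and the last term in (\ref{eq:rec}) is at most $2^{-\ell}$.

For $k\le K$, (\ref{eq:crude}) with $i=12K+4\ell+16$ provides a valid pair with $\psi\le CkK$ and $\phi=2^{-\ell}$. For $k>K$, (\ref{eq:rec}) and $2k'\le k(1+8k^{-1/4})$ give
$$
\frac\psi k+1\le(1+Ck^{-1/4})\left(\frac{\psi'}{k'}+1\right),\qquad
\frac{\phi+2^{-\ell}}k\le(1+8k^{-1/4})\,\frac{\phi'+2^{-\ell}}{k'}.
$$
Since $k'\le2k/3$, the products of these factors along the recursion are bounded by an absolute constant. So every $k$ has a valid pair with $\psi\le Ck\ell^4$ and $\phi\le Ck2^{-\ell}$. By monotonicity,
$$
e_k\bigl(F,2^{\psi+k}\log(ed)\bigr)\le\phi/k\le C2^{-\ell}.
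$$

Choose $\ell=O(\log(e/\delta))$ so that the right side is at most $\delta^2/8$, and let $F$ be uniform on $\{f_1,\dots,f_N\}$. By Markov's inequality, at least half of the $f_i$ satisfy $\|Q_k(f_i-c)\|\le\delta/2$ for some $c$ in the optimal set $\Ccal$. No $c$ serves two of them. Hence $N\le2|\Ccal|$, which proves Proposition \ref{pr:pack}.

\paragraph{Step 4. Proof of Theorem \ref{th:upper}.}
Let $q$ be an odd integer with $2/\epsilon\le q\le4/\epsilon$. Define $f^{\otimes q}(x^1,\dots,x^q)=f(x^1)\cdots f(x^q)$. If $f\in\Fcal_R^d$, then $f^{\otimes q}\in\Fcal_{qR}^{qd}$. For distinct $f,f'\in\Gcal$,
$$
\langle f^{\otimes q},f'^{\otimes q}\rangle=\bigl(1-2\,\err(f,f')\bigr)^q\le e^{-2},
$$
so $\|f^{\otimes q}-f'^{\otimes q}\|\ge1.3$. Take $k=\lceil16qR\rceil$. By (\ref{eq:tail}), applying $Q_k$ moves each of these functions by at most $1/4$. Proposition \ref{pr:pack} with $\delta=1/2$ now gives (\ref{eq:entropy}).

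By maximality, every member of $\Fcal$ is within $\epsilon/2$ of $\Gcal$. The least squares criterion equals four times the empirical error. By Hoeffding's inequality, if $n\ge8\epsilon^{-2}\log(2|\Gcal|/\delta)$, then with probability at least $1-\delta$ all empirical errors over $\Gcal$ are within $\epsilon/4$ of their means. The second assertion follows after enlarging $C$.

\subsection{Running time}

Let $k$ be an integer exceeding a large absolute constant, with $\log d\le k^2$. Put
$$
l=\lceil\log_2k\rceil,\qquad\kappa=\lceil\log_2l\rceil,\qquad\Lambda=\Lambda_{3l}.
$$
For $f\in\Bcal_k^d$, let $f_*=f^{(3l)}$ be as in Lemma \ref{le:trunc}. Then $\|f_*\|_\infty\le\Lambda$, $\|f_*\|\le2$ and $\|f_*-\tilde f\|\le k^{-3}$. The heart of the algorithm is a procedure that replaces any function by one with a short description, while hardly increasing its distance to $f_*$.

\begin{proposition}\label{pr:compress}
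Let $1/k\le\eta\le1$. There is a randomized procedure $\Mcal$ that, given query access to $v$ with $\|v\|_\infty\le\Lambda$, returns a function $\Mcal v$ such that
$$
\EE\|\Mcal v-f_*\|^2\le\|v-f_*\|^2+\eta\qquad\text{for every }f\in\Bcal_k^d.
$$
It makes $2^{O(k/\eta)}$ queries. It constructs $\Mcal v$, and evaluates it at any point without further queries, in time $d^{O(1)}2^{O(k/\eta)}$.
\end{proposition}

Form $\lceil k/l^2\rceil$ \emph{groups}, each consisting of $\lceil l^2/\kappa\rceil$ consecutive \emph{blocks}. The total number $B$ of blocks satisfies $k/\kappa\le B\le4k/\kappa$. Assign each coordinate independently to a uniformly random block, and put $a_*=6l^2$. A binomial variable with mean at most $\mu$ exceeds $a\ge6\mu$ with probability at most $2^{-a}$. Since $\tilde f$ has degree at most $k$, each block $U$ and each group $G$ satisfy
\begin{equation}\label{eq:blocks}
\begin{gathered}
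\EE\|(1-Q_a^U)\tilde f\|^2\le2^{-a}\quad(a\ge6\kappa),\qquad
\EE\|(1-Q_{a_*}^G)f_*\|^2\le4k^{-6},\\
\EE\sum_{j\in U}I_j(f)\le\kappa.
\end{gathered}
\end{equation}

The procedure has one stage for each block, with independent randomness. For some $T\le k^2$, stage $b$ turns a sequence $g_1^{b-1},\dots,g_T^{b-1}$ of functions bounded by $\Lambda$ into another such sequence $g_1^b,\dots,g_T^b$. We start from $g_t^0=v$ for all $t$. We shall prove that
\begin{equation}\label{eq:stage}
\EE\sum_{t=1}^T\|g_t^b-f_*\|^2\le\EE\sum_{t=1}^T\|g_t^{b-1}-f_*\|^2+C_2
\end{equation}
for an absolute constant $C_2$. Take $T=\lceil C_2B/\eta\rceil$, which is at most $k^2$ for large $k$, and let $\Mcal v=T^{-1}\sum_tg_t^B$. The inequality in Proposition \ref{pr:compress} then follows by convexity.

In Steps 1--3 we fix a stage, with block $U$ in group $G$, and write $g_t=g_t^{b-1}$. Expectations are over all randomness of the procedure and over a uniformly chosen fiber.

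\paragraph{Step 1. Locating the variables.}
This step is carried out on each fiber over $G$, with the same random points for all fibers. Within such a fiber, put
$$
\nu_j(g_t)=\sum_{S\ni j}2^{-|S|}\hat g_t(S)^2=\tfrac23\,\EE\left[g_t(y)g_t(y')\left(y_jy_j'-\tfrac12\right)\right].
$$
Here $y$ is uniform on $\Xcal^G$, and $y'$ is obtained by flipping each coordinate independently with probability $1/4$. Note that $\sum_j\nu_j(g_t)\le\Lambda^2$. Let
$$
m_0=(2^{a_*+1}\Lambda^2k^3)^6,\qquad N_0=\lceil2m_0^2\log(2d)\rceil,\qquad M=m_0k^2.
$$
All three numbers are $2^{O(l^2)}$.

Estimate every $\nu_j(g_t)$ by an average over $N_0$ independent pairs $(y,y')$. Each summand is bounded by $\Lambda^2$, so the largest estimation error has mean at most $\Lambda^2/m_0$. Start from $J_0=\emptyset$. Obtain $J_t$ by adding to $J_{t-1}$ the $m_0$ coordinates of $U$ with the largest estimates, or all of $U$ if it has fewer. Then $|J_T|\le M$ and
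$$
\EE\max_{j\in U\setminus J_t}\nu_j(g_t)\le3\Lambda^2/m_0.
$$

Let $\bar P_t$ average out the coordinates in $U\setminus J_t$. On a fiber over $G$, we have $\|Q_{a_*}D_jg_t\|^2\le2^{a_*}\nu_j(g_t)$. By (\ref{eq:hyper}) and H\"older's inequality, on that fiber,
\begin{align*}
|\langle g_t,(1-\bar P_t)Q_{a_*}f_*\rangle|
&\le2^{a_*}\sum_{j\in U\setminus J_t}\nu_j(g_t)^{1/2}\|D_jf_*\|_{3/2}\\
&\le2^{a_*}\Lambda\Bigl(\max_{j\in U\setminus J_t}\nu_j(g_t)\Bigr)^{1/6}\Bigl(\sum_{j\in U}I_j(f_*)\Bigr)^{2/3}.
\end{align*}
The last sum has mean at most $\Lambda k$. Another application of H\"older's inequality gives
\begin{equation}\label{eq:located}
\EE|\langle g_t,(1-\bar P_t)Q_{a_*}^Gf_*\rangle|\le2^{a_*+1}\Lambda^2km_0^{-1/6}=k^{-2}.
\end{equation}

Number the elements of $J_T$ in their order of entry, breaking ties by index. This identifies them with the first $|J_T|$ coordinates of $\Xcal^M$. For a function $c$ on $\Xcal^M$, let $P_tc$ be the function on $\Xcal^U$ obtained by substituting the variables of $J_t$ into the first $|J_t|$ coordinates and averaging over the others.

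Given a fiber over $U$, let $F$ and $F^{(u)}$ be the corresponding fibers of $\bar P_Tf_*$ and $\bar P_Tf^{(u)}$, regarded as functions on $\Xcal^M$. Then $P_tF$ is the fiber of $\bar P_tf_*$.

\paragraph{Step 2. Dictionaries.}
Put $w=5\kappa+1$, $\tau_u=u^9$ for $1\le u<w$, and $\tau_w=l^4$. We construct finite sets $\Acal_0=\{0\},\Acal_1,\dots,\Acal_w$ of functions on $\Xcal^M$, depending only on $k$, with three properties.
\begin{enumerate}
\item[(i)] For $u\ge1$, both $\log|\Acal_u|$ and $\max_{c\in\Acal_u}\|c\|_\infty$ are at most $2^{C\kappa\tau_u}$.
\item[(ii)] $\EE\,\dist(F,\conv\Acal_u)^2\le C4^{-u}$ for all $u$, and $\EE\,\dist(F,\conv\Acal_w)^2\le4k^{-6}$.
\item[(iii)] The sets can be listed in time $2^{O(k)}$, and each member depends on at most $k$ variables.
\end{enumerate}

For $u=w$, let $D=(M+1)^{a_*}$ and $\Acal_w=\{\pm D\chi_S:|S|\le a_*\}$. The Fourier coefficients of $Q_{a_*}F$ have $\ell_1$ norm at most $\sqrt D\Lambda\le D$, so $Q_{a_*}F\in\conv\Acal_w$. Property (ii) follows from (\ref{eq:blocks}), and the other two from $\log D=O(l^4)$.

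For $1\le u<w$, put
$$
a=6\kappa u,\qquad L=4^u\Lambda_u^3,\qquad\delta=2^{-u}/L,\qquad m=(a2^a\delta^{-2})^4.
$$
Then $\log(1/\delta)=O(u^2)$ and $\log m=O(\kappa^2)$, so $m\le M$. A polynomial of degree at most $a$ on $\Xcal^m$ has at most $D'=(m+1)^a$ coefficients. List those whose coefficients are multiples of $\delta/D'$ in $[-1,1]$. Keep a polynomial if its coefficients are all within $\delta/D'$ of those of $Q_a\varphi$ for some $\varphi\in\Bcal_a^m$. This test is a linear program of size $2^{O(m)}$. Among the polynomials kept, greedily choose a maximal set $\Ncal$ with pairwise distances greater than $3\delta$.

Every $Q_a\varphi$ with $\varphi\in\Bcal_a^m$ is within $4\delta$ of $\Ncal$. The witnesses $\varphi$ of the members of $\Ncal$ satisfy the hypothesis of Proposition \ref{pr:pack}, so $\log|\Ncal|\le2^{C\kappa u^9}$.

Let $\Acal_u$ consist of zero and all functions obtained as follows: take a member of $\Ncal$, place it on $m$ of the $M$ coordinates, multiply by $L$, and clip to $[-\Lambda_u,\Lambda_u]$. Since $m\log M\le2^{C\kappa u^2}$, property (i) holds. The construction takes time $\exp(2^{\kappa^{O(1)}})$. As $\kappa=O(\log\log k)$, property (iii) holds too.

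It remains to check (ii). If $I(F^{(u)})\le La$, then $F^{(u)}/L\in\Bcal_a^M$. Lemma \ref{le:screen} and the choice of $m$ then give
$$
\dist(F^{(u)},\Acal_u)\le\|(1-Q_a)F^{(u)}\|+5L\delta.
$$
Here clipping does no harm because $|F^{(u)}|\le\Lambda_u$. Otherwise the distance is at most $\Lambda_u$. By Lemma \ref{le:trunc}, (\ref{eq:blocks}) and Markov's inequality, this second case has probability at most $\Lambda_u/L=4^{-u}\Lambda_u^{-2}$. Lemma \ref{le:trunc} and (\ref{eq:blocks}) also give
$$
\EE\|(1-Q_a)F^{(u)}\|^2\le4\cdot4^{-u},\qquad\EE\|F-F^{(u)}\|^2\le4\cdot4^{-u}.
$$
This proves (ii) for $1\le u<w$. For $u=0$ it follows from $\|f_*\|\le2$.

\paragraph{Step 3. The stage and its error.}
On each fiber over $U$, run $w$ copies of the learner (\ref{eq:ftrl}). Copy $u$ has parameters $u$ and $\tau=\tau_u$, and uses the set
$$
\Ccal_u=\{c-c':c\in\Acal_u,\ c'\in\Acal_{u-1}\}.
$$
By (i), we may take $H=2^{C\kappa\tau_u}$ and a sample size $N_u$ that meets the condition of Lemma \ref{le:online} and satisfies
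\begin{equation}\label{eq:Nu}
N_u\le4^{-u}\omega^{\tau_u},\qquad\omega=2^{O(\kappa)},\quad\omega\ge2.
\end{equation}
The sample points are the same for all fibers.

Let $c_{u,t}$ denote the function $c_{p_{t-\tau_u}}$ of copy $u$. Let $\tilde c_t$ be a deterministic numerical approximation of $\sum_uc_{u,t}$ with $L_2$ error at most $k^{-3}$. Define
$$
h_t=P_t\tilde c_t,\qquad r_t=g_t-h_t,\qquad g_t^b=h_t\text{ clipped to }[-\Lambda,\Lambda].
$$
All copies use the same $r_t$. Since $\tau_u\ge1$, the function $r_t$ depends only on the samples of earlier rounds.

Let $F_u$ be the point of $\conv\Acal_u$ nearest to $F$. Then $F_0=0$ and $F_u-F_{u-1}\in\conv\Ccal_u$. Clipping does not increase the distance to $f_*$, so
\begin{equation}\label{eq:basic}
\|g_t^b-f_*\|^2-\|g_t-f_*\|^2\le2\langle r_t,f_*-h_t\rangle-\|r_t\|^2.
\end{equation}
On each fiber,
$$
f_*-h_t=(1-\bar P_t)f_*+P_t\Bigl(F-F_w+\sum_uc_{u,t}-\tilde c_t\Bigr)+\sum_uP_t(F_u-F_{u-1}-c_{u,t}).
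$$
Write $\Ecal=\EE\sum_t\|r_t\|^2$. We bound the contributions of these three terms to $2\,\EE\sum_t\langle r_t,f_*-h_t\rangle$.

For the first term, split $f_*$ into $Q_{a_*}^Gf_*$ and the remainder. Since $\bar P_th_t=h_t$, we may replace $r_t$ by $g_t$ in the first part and apply (\ref{eq:located}). For the remainder, use $2\langle r,\varphi\rangle\le\|r\|^2/4+4\|\varphi\|^2$ and (\ref{eq:blocks}). The contribution is at most
$$
2Tk^{-2}+\Ecal/4+16Tk^{-6}\le\Ecal/4+C.
$$
By the same elementary inequality and (ii), the second term contributes at most $\Ecal/4+CTk^{-6}$.

For the third term, condition on the partition, the earlier stages, the random points of Step 1 and the fiber. This fixes $P_t$ and $F_u$, so Lemma \ref{le:online} applies to each copy. By (ii), the contribution is at most
$$
\sum_{u=1}^w\left(8u^2\tau_u^2\,\EE\|F_u-F_{u-1}\|^2+\frac2{u^2}+\frac{\Ecal}{4u^2}\right)
\le C\sum_{u=1}^wu^2\tau_u^24^{-u}+C+\frac\Ecal2\le C+\frac\Ecal2.
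$$
For the summand $u=w$ we used $\tau_w^24^{-w}\le l^{-2}$.

The three multiples of $\Ecal$ are cancelled by the last term of (\ref{eq:basic}). This proves (\ref{eq:stage}).

\paragraph{Step 4. The cost.}
We evaluate $g_t^b$ recursively. Assign weight $\omega^t$ to a request for one value of a function with time index $t$.

Suppose first that the lists $J_1,\dots,J_t$ are known for the relevant fiber over $G$. To find $g_t^b(x)$, copy $u$ needs $r_s$ at its sample points for $s\le t-\tau_u$. So we request $g_s^{b-1}$ at the points obtained from $x$ by overwriting $x_U$ with these sample points. The functions $h_s$ that enter $r_s$ are determined by the same data. By (\ref{eq:Nu}), these requests have total weight at most
$$
\sum_uN_u\cdot2\omega^{t-\tau_u}\le\omega^t.
$$
Thus the total weight does not grow as we pass through the blocks of a group.

To evaluate the last stage of a group at time $t$, we first compute the lists of its blocks, in order, for the fiber in question. Each block requires $2N_0$ requests for every $s\le t$, of total weight at most $4N_0\omega^t$. All these requests lie in the same fiber over $G$, so they use the lists already computed. Passing through a group therefore multiplies the total weight by at most $1+4BN_0=2^{O(l^2)}$. There are $\lceil k/l^2\rceil$ groups. Hence evaluating $\Mcal v$ at one point generates at most
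$$
2^{O(k)}\omega^T=2^{O(k/\eta)}
$$
requests in all.

By the time a request reaches $v$, all of its coordinates have been overwritten by random points drawn in advance. The set of queries to $v$ is therefore the same for every evaluation point, and we store the answers once.

Apart from its recursive calls, a request takes time $d^{O(1)}2^{O(k)}$. Indeed, the numbers $N_u$ and $|\Ccal_u|$ are $2^{O(k)}$. By (iii), the values of $P_tc$ and the inner products between members of $\Ccal_u$ can be computed by enumeration. The concave function (\ref{eq:ftrl}) can be maximized to within $2^{-k}$ in time $2^{O(k)}$ by the ellipsoid method. Because of its quadratic term, this determines $c_{p_t}$ to the required accuracy. We round the weights $p$ to a fixed grid, so bit lengths do not grow from one stage to the next. This completes the proof of Proposition \ref{pr:compress}.

\paragraph{Step 5. Proof of Theorem \ref{th:time}(a).}
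We run subgradient descent on the $L_1$ loss, as in Gopalan, Kalai and Klivans (2008), with $\Mcal$ in place of a projection. For such inexact projections, see Kakade, Kalai and Ligett (2009).

Let $\gamma=\epsilon/10$ and $\eta=\gamma^2$. Let $k$ be the least sufficiently large integer with $k\ge40R/\gamma^2$ and $k^2\ge\log d$. Since $\epsilon^{-2}\sqrt{\log d}\le\log d+\epsilon^{-4}$, we have $2^{O(k/\eta)}=d^{O(1)}2^{O(R/\epsilon^4)}$. If $f$ attains $\opt$, then $\|f-f_*\|\le\gamma$ by Lemma \ref{le:trunc}.

Put $z_1=0$ and $s_i=\mathrm{sign}(g-z_i)$. Let $v_i$ be $z_i+\gamma s_i$ clipped to $[-\Lambda,\Lambda]$, and let $z_{i+1}=\Mcal v_i$. Each $z_i$ is evaluated from its own stored table, so the costs of the iterations add. We have $\langle s_i,f_*-z_i\rangle\ge\|g-z_i\|_1-\|g-f_*\|_1$. Proposition \ref{pr:compress} therefore gives
$$
\EE\|z_{i+1}-f_*\|^2\le\EE\|z_i-f_*\|^2-2\gamma\,\EE\bigl(\|g-z_i\|_1-\|g-f_*\|_1\bigr)+2\gamma^2.
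$$
Sum over $i\le\lceil4/\gamma^2\rceil$ and use $\|f_*\|\le2$. For a uniformly random index $i$ in this range,
$$
\EE\|g-z_i\|_1\le\|g-f_*\|_1+3\gamma/2\le2\,\opt+\epsilon/4.
$$

Following Kalai et al.\ (2008), put $h=\mathrm{sign}(z_i-\vartheta)$. If $\vartheta$ is uniform on $[-1,1]$, the mean of $\err(h,g)$ over $\vartheta$ is at most $\|g-z_i\|_1/2$. Drawing $\vartheta$ from a grid of mesh $\epsilon/16$ instead, we get $\EE\,\err(h,g)\le\opt+\epsilon/4$. Since $\opt\le1/2$, Markov's inequality shows that $\err(h,g)\le\opt+\epsilon/2$ with probability at least $\epsilon/4$. Repeat the whole procedure $O(1/\epsilon)$ times, estimate each error within $\epsilon/4$ by random queries, and keep the best. This proves (a).

\paragraph{Step 6. Proof of Theorem \ref{th:time}(b).}
We use the standard decoding argument for the XOR lemma; see, e.g., Impagliazzo et al.\ (2010). Let $q=\lceil320/\epsilon\rceil$. The function $g^{\otimes q}$ is within $q\cdot\opt\le1/16$ of $\Fcal_{qR}^{qd}$. Apply (a) with accuracy $1/16$. In time $d^{O(1)}2^{O(R/\epsilon)}$ and with probability at least $9/10$, we obtain $h'$ with $\err(h',g^{\otimes q})\le1/8$.

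Let $\varphi_i(x)$ be the conditional probability that $h'$ errs, given that its $i$th argument is $x$. Let $\varphi=q^{-1}\sum_i\varphi_i$. The centered functions $\varphi_i(x^i)$ are mutually orthogonal projections of the error indicator. Hence $\sum_i\mathrm{Var}(\varphi_i)\le1/4$ and $\mathrm{Var}(\varphi)\le1/(4q)$. As $\EE\varphi\le1/8$, Chebyshev's inequality gives $\Pi\{\varphi>1/4\}\le16/q\le\epsilon/20$.

Draw $\lceil8\log(20/\epsilon)\rceil$ independent contexts. Each consists of a uniform position $i$ and uniform points $x^j$ for $j\ne i$, at which we query $g$. Given $x$, each context casts the vote
$$
h'(x^1,\dots,x^{i-1},x,x^{i+1},\dots,x^q)\prod_{j\ne i}g(x^j).
$$
This vote differs from $g(x)$ with probability $\varphi(x)$. Let $h(x)$ be the majority vote. By Hoeffding's inequality, $\EE\,\err(h,g)\le\epsilon/20+\epsilon/20$. Markov's inequality completes the proof.

\section*{Appendix A -- Proof of Lemma \ref{le:trunc}}

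Let $\xi=\sum_{j\ge1}\xi_j/(8j^2)$, where the $\xi_j$ are independent and uniform on $[-1,1]$. Then $|\xi|<1/4$. Define $\mu:[-1,1]\to[0,1]$ by
$$
\mu(\cos\theta)=\PP\{|\theta+\xi|\le3/4\},\qquad|\theta|\le\pi.
$$
This equals one for $|\theta|\le1/2$ and zero for $|\theta|\ge1$. Let $\tilde f=\sum_S\mu(e^{-|S|/k})\hat f(S)\chi_S$. The multiplier is one for $|S|\le k/10$ and zero for $|S|\ge k$. The claims about $\tilde f$ follow from (\ref{eq:tail}).

The $i$th Fourier coefficient of $\mu(\cos\theta)$ is a bounded multiple of $\prod_j\mathrm{sinc}(i/(8j^2))$. Every factor with $j\le\sqrt i/4$ is at most $1/2$ in absolute value. Hence $\mu=\sum_i\alpha_iT_i$, where $T_i$ are the Chebyshev polynomials and $|\alpha_i|\le C2^{-\sqrt i/4}$.

Let $\mathsf T$ be the noise operator with parameter $e^{-1/k}$, and put $f^{(u)}=\sum_{i\le Cu^2}\alpha_iT_i(\mathsf T)f$. For $C$ large, $\|f^{(u)}-\tilde f\|\le2^{-u}$. By the three-term recurrence, $T_i(\mathsf T)$ is convolution with a signed measure of total variation at most $3^i$. So $f^{(u)}$ is the convolution of $f$ with a measure of total variation at most $2^{C_0u^2}$. Convolution commutes with $D_j$, and the remaining bounds follow.

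\section*{Appendix B -- Proof of Lemma \ref{le:tensor}}

Let $K=256T^4\Lambda^4\eta^{-2}$ and $N_u=\lceil2^uKH\rceil$. Draw $z_1,z_2,\dots$ uniformly, independently of each other and of $F$. For $s+u<T$, put
$$
\delta_{s,u}=\EE_F\EE_y\max_{c\in\Rcal_u}\left|\EE_z\bigl[(\mathsf UA_s)(y,z)(\mathsf Vc)(z)\bigr]-\frac1{N_u}\sum_{i\le N_u}(\mathsf UA_s)(y,z_i)(\mathsf Vc)(z_i)\right|.
$$
The summands are bounded by $\Lambda^2$. By the maximal inequality for finitely many subgaussian variables, the mean of $\delta_{s,u}$ over the $z_i$ is at most
$$
\Lambda^2\sqrt{2\log(2|\Rcal_u|)/N_u}\le2\Lambda^2/\sqrt K.
$$
We can therefore fix the $z_i$ so that $8\sum_{s+u<T}\delta_{s,u}\le\eta$.

For $0\le t<T$, let
$$
Z_t=\bigl(A_s(\cdot,z_i):\ s\le t,\ i\le N_{t-s}\bigr).
$$
These variables generate an increasing sequence of $\sigma$-fields. The logarithm of the number of values of $Z_t$ is at most $\sum_{s\le t}N_{t-s}2^sH\le2^{t+1}TKH^2$, as required. Let $E_t=\EE[\,\cdot\,|Z_t]$ and $G_t=E_tF$, and let $E_T$ be the identity.

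Write $\langle g,g'\rangle_*=\langle\mathsf Ug,\mathsf Vg'\rangle$, which is a semi-inner product. For $s+u<T$ and $s+u\le t\le T$, define
$$
\Gamma_t(s,u)=\EE\langle A_s-E_tA_s,B_u-E_tB_u\rangle_*=\EE\langle\mathsf UA_s,\mathsf V(B_u-E_tB_u)\rangle.
$$
We claim that $|\Gamma_t(s,u)|\le2\delta_{s,u}$. This is clear for $t=T$. For $t<T$, replace the average over $z$ in the last expression by the average over $z_1,\dots,z_{N_u}$. The rows of $B_u$ and of $E_tB_u$ lie in $\conv\Rcal_u$, so this changes the value by at most $2\delta_{s,u}$. The new value is zero, because the columns $(\mathsf UA_s)(\cdot,z_i)$ with $i\le N_u$ are determined by $Z_t$. This proves the claim.

Let $\Delta_r=E_r-E_{r-1}$ for $1\le r\le T$. If $r=s+u+1$, then
$$
\EE\langle\Delta_rA_s,\Delta_rB_u\rangle_*=\Gamma_{r-1}(s,u)-\Gamma_r(s,u)\le4\delta_{s,u}.
$$
Expanding $\|g-a-b\|_*^2\ge0$ gives $\|g\|_*^2\le\|g-a\|_*^2+\|g-b\|_*^2+2\langle a,b\rangle_*$. Hence
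$$
\EE\|\Delta_rF\|_*^2\le\EE\|\Delta_r(F-A_s)\|_*^2+\EE\|\Delta_r(F-B_u)\|_*^2+8\delta_{s,u}.
$$
Sum this over all pairs with $s+u<T$. Each $r$ occurs $r$ times, so the left side becomes
$$
\sum_{r=1}^Tr\,\EE\|\Delta_rF\|_*^2=\sum_{t<T}\EE\|F-E_tF\|_*^2.
$$
For fixed $s$, distinct $u$ give distinct $r$. By orthogonality of martingale differences, the first terms on the right then sum to at most $\EE\|F-A_s\|_*^2$. The second terms are handled in the same way for fixed $u$. This proves (\ref{eq:tensor}).

\section*{Appendix C -- Proof of Lemma \ref{le:online}}

Put $\lambda=8u^2\tau^2$ and $\beta=1/(u^2H)$. Write (\ref{eq:ftrl}) as $\Phi_t(p)=\sum_{s\le t}\hat\ell_s(p)-\Psi(p)$, where $\hat\ell_s$ is linear and $0\le\Psi(p)\le\frac\lambda2\|c_p\|^2+\beta H$. Let $\ell_t(p)=\langle r_t,P_tc_p\rangle$ and $\xi_t=\hat\ell_t-\ell_t$. Put
$$
\alpha_t=\|c_{p_t}-c_{p_{t-1}}\|,\qquad\sigma_t=\|p_t-p_{t-1}\|_{\ell_1}.
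$$
Since $p_{t-1}$ maximizes $\Phi_{t-1}$, strong concavity and Pinsker's inequality give
$$
\Phi_t(p_t)\le\Phi_{t-1}(p_{t-1})+\hat\ell_t(p_t)-\tfrac\lambda2\alpha_t^2-\tfrac\beta2\sigma_t^2.
$$
Choose $p$ with $c_p=c$. Summing over $t$ and using $\Phi_T(p)\le\Phi_T(p_T)$, we obtain
\begin{equation}\label{eq:btl}
\sum_t\hat\ell_t(p-p_t)\le\Psi(p)-\sum_t\left(\tfrac\lambda2\alpha_t^2+\tfrac\beta2\sigma_t^2\right).
\end{equation}

Now decompose
$$
\ell_t(p-p_{t-\tau})=\hat\ell_t(p-p_t)+\xi_t(p_{t-1}-p)+\xi_t(p_t-p_{t-1})+\ell_t(p_t-p_{t-\tau}).
$$
The second term has mean zero, since the samples of round $t$ are fresh. The third term is at most $\|\xi_t\|_{\ell_\infty}^2/(2\beta)+\beta\sigma_t^2/2$. By Nemirovski's inequality (see, e.g., B\"uhlmann and van de Geer, 2011, Chapter 14), the conditional mean of $\|\xi_t\|_{\ell_\infty}^2$ given the past is at most
$$
\frac{C\log(2|\Ccal|)}N\,\EE_y\max_{c'\in\Ccal}\bigl[r_t(y)(P_tc')(y)\bigr]^2\le\frac{CH^3\|r_t\|^2}N.
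$$
The fourth term is at most
$$
\|r_t\|\sum_{0\le i<\tau}\alpha_{t-i}\le\frac{\tau^2}{2\lambda}\|r_t\|^2+\frac\lambda{2\tau}\sum_{0\le i<\tau}\alpha_{t-i}^2.
$$
Sum over $t$ and apply (\ref{eq:btl}). The terms in $\alpha_t^2$ and $\sigma_t^2$ are absorbed, leaving
$$
\EE\sum_t\ell_t(p-p_{t-\tau})\le\Psi(p)+\left(\frac{\tau^2}{2\lambda}+\frac{CH^3}{2\beta N}\right)\EE\sum_t\|r_t\|^2.
$$
Both terms in the parentheses are at most $1/(16u^2)$ when $C_1$ is large. This completes the proof.

\end{document}
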